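\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{{\cal H}}
\newcommand{\bP}{{\bf P}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}

\begin{document}
\title{Quantum Teichm\"uller spaces at strong coupling: Irreducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

{\bf Abstract.} The quantum dilogarithm intertwiners are unitary when the Planck constant $\hbar$ is positive, and also when $|\hbar|=1$. In both cases they generate a projective unitary representation of the mapping class group of a punctured surface. We prove that for $|\hbar|=1$, $-1<\Re\hbar<0$, that is for central charge $1<c<13$, this representation is irreducible. The result holds in every genus, provided the Teichm\"uller space has complex dimension at least two and the boundary lengths are small, for instance zero.

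\vskip 3mm
The quantization of Teichm\"uller spaces is due to Chekhov and Fock \cite{CF} and Kashaev \cite{K1}. Fock and Goncharov \cite{FG1,FG2} constructed the intertwiner for an arbitrary cluster mutation, and obtained representations of cluster modular groups analogous to the Weil representation. Write $\hbar=b^2$ and $c=1+6(b+b^{-1})^2$. Positive $\hbar$ give $c\geq 25$. The range $1<c<25$ is the strongly coupled regime $|b|=1$, see \cite{FKV,K2}.

The first question about a unitary representation is whether it is irreducible. The quantized coordinates act irreducibly by construction, see \cite{Ki}, but this says nothing about the discrete group alone. For finite dimensional quantum representations there are the irreducibility theorems of Roberts \cite{Ro} and of Koberda and Santharoubane \cite{KS}; the latter, like ours, moves a puncture around the surface. We know of no earlier case in which the mapping class group was shown to act irreducibly on the Hilbert space of quantum Teichm\"uller theory.

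We prove this for $1<c<13$, for the group and for each of its subgroups of finite index. So in this range every bounded operator is a strong limit of linear combinations of mapping classes, and the only bounded observables invariant under the group are the constants. The theorem makes no assertion for $c\geq 13$, in particular for positive $\hbar$.

\vskip 3mm
Here is the idea. The Dehn twist along a curve $\alpha$ acts by $e^{2\pi i\bP_\alpha^2}$, where $\bP_\alpha\geq0$ is the rescaled length operator. So it sees $\bP_\alpha^2$ only modulo integers. Nevertheless, an operator $E$ commuting with the twist commutes with $\bP_\alpha$ if it preserves a dense space spanned by vectors on which curves crossing $\alpha$ have bounded length.

The group itself produces such vectors. The representation attached to a sphere with four holes becomes tempered in the limit when one of the holes gets long. Hence operators which vanish in tempered representations confine the lengths of the holes. It remains to see that no vector is killed by all these operators. A holomorphic modular form with values in the Hilbert space shows that, for such a vector, a puncture can always be moved across a curve of a pants decomposition so that $\sum\bP_\beta^2$ drops by a fixed amount. This cannot continue forever.

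The weight of the modular form is $1+2V$, where $V=(c-13)/24+\sum P_j^2$ is the quantum volume of the four-holed sphere of \cite{CEMR}. This is the origin of the number $13$. The link between small weight and irreducibility is familiar from the theorem of Cowling and Steger \cite{CS} on restrictions to lattices, whose proof needs an ambient Lie group.

The modular form is the four-point conformal block, defined by Zamolodchikov's recursion \cite{Z}. Its transformation law is the one proposed by Ponsot and Teschner \cite{PT}, see also \cite{E}; for $c>25$ global blocks are constructed in \cite{BGKRX}. We claim no novelty for this law. Since we need it at $|b|=1$, we derive it directly from the intertwiners, without using the Virasoro algebra.

\vskip 3mm
Section 2 introduces the representation and the length operators. Section 3 recovers lengths from Dehn twists, and Section 4 treats the sphere with four punctures. The main result is Theorem \ref{main}. Standard facts on special functions, quoted as {\bf A1}--{\bf A3} and {\bf B1}--{\bf B4}, are listed in Section 6.

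\section{Quantum Teichm\"uller spaces}

\subsection{Basic definitions}

Throughout the paper
$$
b=e^{i\theta},\quad 0<\theta<\frac\pi2,\qquad Q=b+b^{-1}=2\cos\theta,\qquad
\eta:=\frac{13-c}{24}=\frac12-\frac{Q^2}4 .
$$
We use the functions $\Gamma_b$, $S_b$, the quantum dilogarithm $\Phi$ and the quantum logarithm $\phi$ of Section 6. A sign $\pm$ in the argument of $\Gamma_b$, $S_b$ or $\Phi$ means the product over both signs.

Let $\Sigma$ be an oriented surface, each component of which has punctures and negative Euler characteristic. Attach to each puncture $p$ a real number $P_p$, its {\it momentum}. It is the boundary length divided by $4\pi b$. Let $T$ be an ideal triangulation, possibly with self-folded triangles. Let $\eps^+_{ek}$ be the number of corners of $T$ in which the edge $e$ follows the edge $k$, and $\eps_{ek}=\eps^+_{ek}-\eps^+_{ke}$. The relations
$$
[x_e,x_k]=\frac{\eps_{ek}}{2\pi i},\qquad \sum_{\mbox{\scriptsize ends of edges $e$ at $p$}}x_e=2P_p
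$$
have a unique irreducible Weyl representation, in a Hilbert space $\cH(\Sigma)$. The flip of an edge $k$ acts by $x'_k=-x_k$ and
\begin{equation}\label{flip}
x_e'=\Phi(x_k)\,(x_e+\eps^+_{ek}x_k)\,\Phi(x_k)^{-1}=x_e+\eps^+_{ek}x_k-\eps_{ek}\,\phi(x_k),\qquad e\neq k .
\end{equation}
By the pentagon relation, this defines operators $x^T_e$ in $\cH(\Sigma)$ for all triangulations $T$ \cite{CF,K1,FG2,K2}. For each element $g$ of the pure mapping class group $\Gamma_\Sigma$ there is a unitary $\pi(g)$, unique up to a scalar, conjugating $x^T_e$ to $x^{gT}_{ge}$. This is our representation.

A unitary representation of a discrete group $F$ is {\it tempered} if it is weakly contained in the regular one. Equivalently, it kills the kernel ${\cal J}(F)$ of the map $C^*(F)\to C^*_r(F)$. This property is not affected by twisting with a unitary character, and can be checked on a subgroup of finite index.

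\subsection{Length operators and cutting}

All curves are simple, closed and essential. A family of disjoint non-isotopic curves is {\it admissible} if each component of its complement contains a puncture. For such a family there is a triangulation containing an {\it annulus} around each curve $\alpha$, made of two triangles $(l_1,e_0,e_1)$ and $(l_2,e_0,e_1)$. We number the edges so that $\eps_{e_0e_1}=2$ and $\eps_{e_1l_i}=\eps_{l_ie_0}=1$. Local computations are written for distinct sides; when sides are identified, their variables add. Put
$$
x_i=x_{e_i},\qquad u=\frac{x_0+x_1}2,\qquad w=\frac{x_1-x_0}2 .
$$
Then $\cH(\Sigma)=L^2(\R,du)\otimes{\cal K}$, with $w=-(2\pi i)^{-1}\partial_u$. The flip of $e_1$ realizes the Dehn twist along $\alpha$. By (\ref{flip}) it acts by $D=\Phi(u+w)e^{2\pi iu^2}$.

\begin{theorem}[Kashaev \cite{K2,K3}]\label{kash}
Put $\Psi_P(u)=S_b(-i(u+i0)\pm iP)$ and $\nu(P)=4\sinh(2\pi bP)\sinh(2\pi P/b)$. The map $f\mapsto\int_0^\infty\Psi_Pf(P)\nu(P)dP$ is a unitary operator $L^2(\R_+,\nu)\to L^2(\R)$. It transforms multiplication by $e^{2\pi iP^2}$ into $D$.
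\end{theorem}

The {\it length operator} $\bP_\alpha$ is multiplication by $P$. Let $\Sigma_\alpha$ be the surface cut along $\alpha$, with two new punctures. The next statement is a version of Teschner's factorization \cite{T}. The identity (\ref{baxter}) in its proof is the eigenvalue formula for the Baxter operator, cf.\ \cite{SS}.

\begin{proposition}\label{cut}
a) The operator $\bP_\alpha$ does not depend on the triangulation.

b) It is diagonalized by a decomposition $\cH(\Sigma)=\int_0^\infty\cH(\Sigma_\alpha)\,dP$, in which both new punctures have momentum $P$. The decomposition is canonical up to scalars in the fibers.

c) If $\{\alpha,\beta\}$ is admissible, then $\bP_\beta$ acts in the fibers as the length operator of $\beta$ in $\Sigma_\alpha$, and the cuts along $\alpha$ and $\beta$ commute.
\end{proposition}

{\bf Proof}. Replace the annulus by two self-folded triangles with loops $l_1,l_2$. Assign $x_{l_i}+u-P$ to the loops and $2P$ to the folded edges, and keep the other variables. These operators commute with $u$ and $w$. They give the irreducible representation attached to $\Sigma_\alpha$ in the space ${\cal K}$. This defines the decomposition. Part c) follows from a) and b) by taking a triangulation containing both annuli.

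Flips act transitively on triangulations of an orbifold \cite{FST}. Treating the new punctures as orbifold points, we see that two triangulations containing an annulus around $\alpha$ are related by moves of three kinds. The first are flips of edges outside the annulus, and the second are flips of $e_0,e_1$. Both evidently respect $\bP_\alpha$ and the decomposition.

The third move takes a loop $l=l_i$ to the opposite vertex of the adjacent triangle. In $\Sigma$ it consists of the flips of $l$, $e_1$ and $e_0$. Put $y=x_l+u$. By (\ref{flip}) the move is a linear map followed by conjugation by
$$
K=\Phi(y-u)\,\Phi(y+w)\,\Phi(y+u).
$$
The linear map gives $u,w,-y$ as the variables $u,w,y$ of the new annulus. It adds $2y$ to the side $e$ of the adjacent triangle with $\eps_{el}=1$, and changes nothing else. In $\Sigma_\alpha$ the move consists of the flips of the loop and of the folded edge. It is given by the same linear map and conjugation by $\Phi(y\pm P)$. So we need the identity
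\begin{equation}\label{baxter}
K=\Phi(y\pm\bP_\alpha).
\end{equation}

Let $\psi$ have a smooth transform $f$ with compact support in $(0,\infty)$. On this support $\Psi_P(u)$ is the sum of a Hilbert--Schmidt kernel and two terms of the form $a_\pm(P)/(u\pm P+i0)$. Hence, as $n\to+\infty$,
$$
D^{-n}\psi=-2\pi i\,e^{-2\pi inu^2}(a_+\nu f)(-u)+o(1).
$$
On these vectors $w$ tends to $-\infty$, and functions of $\bP_\alpha$ act asymptotically as functions of $-u$. So $D^nKD^{-n}\psi\to\Phi(y\pm\bP_\alpha)\psi$. On the other hand $KDK^{-1}$ represents the same Dehn twist as $D$. Thus $D^nKD^{-n}=\chi^nK$ for a scalar $\chi$. It follows that $\chi=1$ and (\ref{baxter}) holds. The proposition is proved.

\section{From Dehn twists to lengths}

\begin{definition}
Let $\bP$ be the multiplication by $P$ in a space identified with $L^2(\R_+,\nu)\otimes{\cal K}$. A vector is {\em band-limited} for $\bP$ if it has bounded support. It is {\em regular} for $\bP$ if it extends to a holomorphic ${\cal K}$-valued function of at most exponential growth in some strip $|\Im P|<\delta$.
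\end{definition}

For $\bP_\alpha$ we use the identification of Theorem \ref{kash}. It depends on the triangulation. The moves in the proof of Proposition \ref{cut} multiply the transform by a constant unitary, by $e^{\pm2\pi iP^2}$, or by $\Phi(y\pm P)^{\pm1}$. The last factor has exponential growth in a thin strip, uniformly in $y\in\R$, by {\bf B2} and {\bf B3}. So the linear space of regular vectors depends only on $\alpha$.

\begin{lemma}\label{band}
Let $\alpha$ and $\gamma$ be admissible curves which intersect essentially. A vector band-limited for $\bP_\gamma$ is regular for $\bP_\alpha$.
\end{lemma}

{\bf Proof}. We use shear coordinates of real laminations \cite{FG3}. They transform by (\ref{flip}) with $\phi(x)$ replaced by $x_+=\max(x,0)$. Half the intersection number with $\gamma$ is a piecewise linear function ${\cal N}$. It is the tropicalization of the trace of $\gamma$, so it is convex in every coordinate system. In the annulus around $\gamma$ it equals $\max(u,-u,w)$. Consider the following property of a vector $\psi$ and a triangulation $T$:

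\vskip 2mm
$(\ast)$ {\it For small $\delta>0$ and all linear forms $v\leq{\cal N}$, the vector $\psi$ is in the domain of $e^{\delta v(x^T)}$.}
\vskip 2mm

A band-limited $\psi$ satisfies $(\ast)$ if $T$ contains the annulus around $\gamma$. Indeed, by {\bf B2} the function $\psi(u)$ is of Hardy class in a thin strip above the real axis, and decays there exponentially.

Let us show that $(\ast)$ survives the flip of an edge $k$. Put $t=x_k$. A linear form $v'\leq {\cal N}$ in the new coordinates is quantized by $\Phi(t)v\Phi(t)^{-1}$, with $v$ linear in the old ones. Tropically $v'=v-rt_+$, where $[v,t]=r/2\pi i$. The case $r=0$ is trivial. Otherwise realize $v$ as $(r/2\pi i)\partial_t$. The domain of $e^{\delta v}$ is the Hardy space $H^2$ of the strip between $\Im t=0$ and $\Im t=-\delta r/2\pi$. We know that $e^{-\pi i\kappa t^2}\psi\in H^2$ whenever $v-\kappa rt\leq{\cal N}$, and we need $\Phi^{-1}\psi\in H^2$.

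If $r<0$, both $\kappa=0$ and $\kappa=1$ are allowed, and $|\Phi^{-1}|\leq C(1+|e^{-\pi it^2}|)$ in the strip. If $r>0$, then $\min(v,v-rt)\leq{\cal N}$. By convexity of ${\cal N}$ some $\kappa\in[0,1]$ is allowed, and $e^{\pi i\kappa t^2}\Phi^{-1}$ is bounded in the strip. So $(\ast)$ holds for all $T$.

Now take an annulus around $\alpha$. After twisting it, we may assume that a segment of $\gamma$ crosses $l_1,e_1,l_2$ consecutively. The coordinate $x_1$ of a lamination is the weight of its segments of this kind, minus the weight of its segments crossing $e_0,e_1,e_0$. The latter intersect $\gamma$. Therefore $-x_1\leq2{\cal N}$, and $\psi$ is in the domain of $e^{-2\pi\delta x_1}$ for small $\delta$. This means that $e^{-\pi iu^2}\psi(u)$ is of Hardy class in $-\delta<\Im u<0$. In the transform $\int S_b(iu\pm iP)\psi(u)du$ move the contour to $\Im u=-\delta$. By {\bf B2} and the Cauchy--Schwarz inequality the result is holomorphic, of exponential growth, for $|\Im P|<\delta/2$. The lemma is proved.

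\begin{lemma}\label{thr}
Let $\psi$ be regular for two operators $\bP$ and $\bP'$. Suppose that $e^{2\pi iN\bP^2}$ and $e^{2\pi iN\bP'^2}$ are proportional for some integer $N\geq1$. Then $\psi$ has the same spectral measure for $\bP$ and for $\bP'$.
\end{lemma}

{\bf Proof}. Assume $\psi\neq0$. Its spectral density $\rho(P)=\nu(P)\langle\psi(P),\psi(\overline P)\rangle$ for $\bP$ is holomorphic in a strip. Its spectral density for $e^{2\pi iN\bP^2}$ at the point $e^{2\pi ih}$ is
\begin{equation}\label{dens}
\sum_{n\in\Z,\ n+h>0}\frac{\rho(P_n)}{2NP_n},\qquad P_n=\sqrt{(n+h)/N}.
\end{equation}
We claim that the tail of this series converges uniformly for bounded complex $h$.

The function $g=\nu^{1/2}\psi$ has exponential growth in a half-strip $\Re P\geq1$, $|\Im P|\leq\delta$, and is square integrable on the real axis. For large $a$ the function $e^{iaP^2}g$ decays on the upper side. By the Phragm\'en--Lindel\"of principle it is of Hardy class in the upper half of the half-strip. The same holds for $e^{-iaP^2}g$ in the lower half. The factors $|e^{\pm iaP^2}|$ are bounded below for $|\Im P|\leq C/\Re P$. So by the maximal theorem $g^*(x)=\sup_{|y|\leq C/x}\|g(x+iy)\|$ is square integrable at infinity. The mean value inequality on discs of radius $n^{-1/2}$ bounds the $n$-th term of (\ref{dens}) by a constant times the integral of $g^{*2}$ over an interval of length $O(n^{-1/2})$ around $\sqrt{n/N}$. These intervals have bounded overlap, and the claim follows.

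Thus (\ref{dens}) is real analytic for $h\notin\Z$. Near $h=0$ it is an analytic function plus the term $\rho(P_0)/2NP_0$, which is present only for $h>0$. So the density has exactly one singular point on the circle, and the proportionality constant is $1$. The difference between the density for $h>0$ and its continuation from $h<0$ determines $\rho$ near $0$, hence everywhere. The lemma is proved.

\section{The sphere with four punctures}

In this section $Z$ is a sphere with punctures of momenta $P_1,\ldots,P_4$, and $\alpha_1,\alpha_2$ are curves meeting twice. The group $\Gamma_Z$ is freely generated by the two Dehn twists. We let them act by $e^{2\pi i\bP^2_{\alpha_1}}$ and $e^{2\pi i\bP^2_{\alpha_2}}$.

\subsection{The kernel and its difference equation}

Take an annulus around $\alpha_1$ with vertices $2,4$. Its loops at $2$ and $4$ enclose self-folded triangles around $1$ and $3$. Flipping the two loops and then the two folded edges gives an annulus around $\alpha_2$. Every pair $\alpha_1,\alpha_2$ arises in this way, for a suitable numbering of the punctures. Put
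$$
m=(P_2-P_1,\,P_2+P_1,\,P_4-P_3,\,P_4+P_3),\qquad M=\tfrac12\sum m_j,\qquad m_j'=M-m_j,\qquad a_j=\tfrac Q2+im_j .
$$
By (\ref{flip}) the new variables $(u',w')$ are obtained from $(M-u,\,2u-w-M)$ by conjugation by $\prod_j\Phi(m_j-u)$. By {\bf B3} this is the same as conjugating $(M-u,-w)$ by $\prod_jS_b(a_j-iu)$.

We write functions of $P$ as functions of $\la=iP$. The unitary operator $U_m$ of $L^2(\R_+,\nu)$ passing from the $\alpha_1$-transform to the $\alpha_2$-transform is then $U_mf(\la')=\int_0^\infty I_m(iP,\la')f(iP)\nu(P)dP$, where
\begin{equation}\label{ker}
I_m(\la,\la')=\int\frac{S_b(z\pm\la)\,S_b(z+iM\pm\la')}{\prod_jS_b(z+a_j)}\,\frac{dz}i=I_{-m'}(\la',\la).
\end{equation}
The contour goes upwards and separates the poles of the numerator from the zeros of the denominator. The integrand decays as $e^{-2\pi Q|\Im z|}$. This is the integral of \cite{PT,Ru}; its appearance here is known \cite{NT}. It is analytic for imaginary $\la,\la'$.

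\vskip 3mm
{\it Spaces of meromorphic functions}. Let $\Lambda$ be the lattice of points $\la_{r,s}=(rb+s/b)/2$, $r,s\in\Z$. Call a real $m$ {\it generic} if none of the numbers $im_j$, $im_j\pm im_l$ $(j\neq l)$, $2im_j$ lies in $\Lambda$, and the same holds for $m'$. We assume this until the end of Step 3 in Section 4.2.

Let ${\cal W}_m$ be the space of even meromorphic functions $f$ such that $f/\prod_j\Gamma_b(a_j\pm\la)$ is entire, $f$ grows at most exponentially in vertical strips, and
\begin{equation}\label{Z}
f(\la_{r,s})=(-1)^{rs}f(\la_{r,-s}),\qquad r,s\in\Z .
\end{equation}
Let ${\cal S}_m\subset{\cal W}_m$ consist of the functions which decay in vertical strips faster than any exponential. The function $S_b(z\pm\la)$ satisfies (\ref{Z}) by {\bf B1}, and the poles of (\ref{ker}) come from pinching of the contour. So $I_m$ belongs to ${\cal W}_{-m}$ as a function of $\la$, and to ${\cal W}_{m'}$ as a function of $\la'$.

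Put $[x]=2\sin\pi bx$ and
$$
\sigma_m(\la)=\frac{\prod_jS_b(Q-a_j+\la)}{S_b(2\la)},\qquad
A_m(\la)=\frac{\sigma_m(b-\la)}{\sigma_m(-\la)}=\frac{\prod_j[Q-a_j-\la]}{[-2\la][b-2\la]} .
$$
Note that $|\sigma_m(iP)|^2=\nu(P)$. Define $B_{-m}(\la)$ by the partial fraction expansion
\begin{equation}\label{pf}
2\cos2\pi b(z+iM)+\frac{\prod_j[z-b+a_j]}{[z-b+\la][z-b-\la]}
=A_{-m}(\la)\frac{[z-\la]}{[z-b+\la]}+A_{-m}(-\la)\frac{[z+\la]}{[z-b-\la]}+B_{-m}(\la).
\end{equation}
This is possible because the left side is rational in $e^{2\pi ibz}$, is finite at $0$ and $\infty$, and has the same residues as the right side. Set
$$
L_mf(\la)=A_m(\la)f(\la-b)+A_m(-\la)f(\la+b)+B_m(\la)f(\la).
$$

The coefficients are $1/b$-periodic and bounded away from their poles. The poles are simple and lie at points $\la_{r,s}$ with $|r|\leq1$. The function $B_m$ is even, hence regular at $\la_{0,s}$. At $\la_{1,s}$ we have
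\begin{equation}\label{res}
{\rm Res}\,A_m={\rm Res}\,A_{-m}=-(-1)^s\,{\rm Res}\,B_{\pm m}.
\end{equation}
So $B_{-m}-B_m$ is a constant. Put $L=L_m+B_{-m}-B_m$. Part a) of the next lemma is Ruijsenaars' equation \cite{Ru}.

\begin{lemma}\label{diff}
a) In the variable $\la$ one has $L_{-m}I_m=2\cos(2\pi b\la')I_m$. In the variable $\la'$ one has $L_{m'}I_m=2\cos(2\pi b\la)I_m$.

b) The operator $L$ preserves ${\cal S}_m$, and $U_mLf=2\cos(2\pi b\la')\,U_mf$ for $f\in{\cal S}_m$.
\end{lemma}

{\bf Proof}. a) Multiply the integrand of (\ref{ker}) by (\ref{pf}). By {\bf B1} the right side gives $L_{-m}I_m$. In the second term on the left substitute $z\to z+b$. It becomes the original integrand times $2\cos2\pi b\la'-2\cos2\pi b(z+iM)$. This gives the first equation. The second follows from the symmetry in (\ref{ker}).

b) The new poles of $f(\la\mp b)$ are cancelled by zeros of $A_m(\pm\la)$. At $\la_{0,s}$ the residues of the first two terms of $Lf$ cancel, since $f(\la_{-2,s})=f(\la_{2,s})$. At $\la_{1,s}$ we have $f(\la-b)=(-1)^sf(\la)$, so there is no pole by (\ref{res}). Condition (\ref{Z}) for $Lf$ with $|r|\geq2$ follows from periodicity of the coefficients. For $r=1$ the value $Lf(\la_{1,s})$ contains in addition the term $-{\rm Res}\,A_m\cdot(f'(\la_{1,-s})+(-1)^sf'(\la_{1,s}))$, which also satisfies (\ref{Z}). So $Lf\in{\cal S}_m$.

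Let $g\in{\cal W}_{-m}$, and regard $\nu$ as a function of $\la$. Put
$$
X(\la)=\nu(\la)\bigl(A_m(\la)f(\la-b)g(\la)-A_{-m}(\la)g(\la-b)f(\la)\bigr).
$$
Since $\nu(\la+b)A_{\mp m}(\la+b)=\nu(\la)A_{\pm m}(-\la)$, we have
$$
\nu\,(g\,Lf-f\,L_{-m}g)=X(\la)-X(\la+b).
$$
For small $\delta>0$ the function $X$ is holomorphic in $\delta\leq\Re\la\leq\delta+Q/2$. Indeed, its residues at $\la_{1,s}$ vanish by (\ref{Z}) and (\ref{res}). The poles of $f$ at $a_j$ and of $g$ at $Q-a_j$ are cancelled by zeros of $A_{-m}$ and $A_m$. So the integral of the left side over $\Re\la=\delta$, and hence over $\Re\la=0$, is zero. Take $g=I_m(\cdot,\la')$ and use a). The lemma is proved.

\begin{lemma}\label{bound}
Fix $\delta>0$. Let $P\geq0$ and $y=\Re\la'\geq0$, and let $\la'$ be at distance at least $\delta$ from $\Lambda$ and from all $\Lambda\pm im'_j$. Then
$$
e^{\pi QP}\,|\sigma_{m'}(\la')I_m(iP,\la')|\leq(2+P+|\la'|)^C\bigl(e^{2\pi yP}+e^{Cy\log(2+y)}\bigr).
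$$
\end{lemma}

{\bf Proof}. First let $\la'=y+ix$ with $|y|\leq Q/2$, and put $\rho=2+P+|x|$. Take the contour $\Re z=\delta/2\rho$, with a narrow detour around the pole $\pm\la'-iM$ reaching $\Re z=|y|+\delta/2\rho$. Put $\xi=|\Im z|$, $d=\max(\xi,P)$, $d'=\max(\xi,|x|)$. By {\bf B2} the integrand, multiplied by $e^{\pi Q(P+|x|)}$, is at most
$$
\rho^C\exp\Bigl(-\pi Q(d-P+d'-|x|)+2\pi\,\Re z\,(d+d'-2\xi)+2\pi|y|\min(\xi,|x|)\Bigr).
$$
Off the detour the second term in the exponent is bounded, and the third is at most $2\pi|y|P+\pi Q(d-P)$. On the detour $\xi=|x|+O(1)$. If $|x|\geq P$, the same two statements hold there. If $|x|<P$, the last two terms add up to at most $2\pi|y|P+O(1)$. The integrand decays exponentially for $\xi>\rho$, and $|\sigma_{m'}(\la')|\leq Ce^{\pi Q|x|}$. So $v=e^{\pi QP}\sigma_{m'}I_m$ satisfies $|v|\leq\rho^Ce^{2\pi|y|P}$ in this strip.

By Lemma \ref{diff}a),
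$$
v(\la'+b)=\bigl(2\cosh2\pi bP-B_{m'}(\la')\bigr)v(\la')-A_{m'}(\la')A_{m'}(b-\la')\,v(\la'-b).
$$
The functions $A_{m'},B_{m'}$ are bounded at the points involved. So $j$ steps, which increase $y$ by $jQ/2$, multiply the estimate by at most $C(e^{\pi QP}+C)^j$. This is $O(e^{\pi QPj})$ if $e^{\pi QP}\geq j$, and at most $(Cj)^j$ otherwise. The lemma is proved.

\subsection{A modular form with values in the Hilbert space}

Put
$$
n_m(\la)=16^{-\la^2}\,\frac{\prod_j\Gamma_b(a_j\pm\la)}{\Gamma_b(Q\pm2\la)},\qquad
k=\frac{Q^2}2+\sum_jm_j^2=1+2\Bigl(\sum_jP_j^2-\eta\Bigr).
$$
The number $k$ is the same for $m$ and $m'$. By {\bf A3}, as $\la\to\infty$ in a right half-plane,
\begin{equation}\label{jost}
\sigma_mn_m=16^{-\la^2}\,\frac{\prod_j\Gamma_b(\frac Q2+\la\pm im_j)}{\Gamma_b(2\la)\Gamma_b(Q+2\la)}\sim C_0\,\la^{k-1/2},
\end{equation}
with $C_0\neq0$ independent of $m$.

Let $\Im\tau>0$ and $q=e^{\pi i\tau}$. The zeros of $n_m$ are simple and lie at $\pm\la_{r,s}$, $r,s\geq1$. For a function $f=n_mR\,e^{-\pi i\tau\la^2}$, condition (\ref{Z}) reads
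\begin{equation}\label{ZR}
{\rm Res}_{\la_{r,s}}R=c_{r,s}\,q^{rs}R(\la_{r,-s}),\qquad c_{r,s}=(-1)^{rs}\frac{n_m(\la_{r,-s})}{n_m'(\la_{r,s})},\qquad r,s\geq1 .
\end{equation}
By {\bf A2},
$$
c_{r,s}=\pm\prod_{(r',s')}\prod_{j=1}^4(im_j+\la_{r',s'})\Big/\prod_{(r'',s'')\neq(0,0)}\la_{r'',s''},
$$
with a sign independent of $m$. Here $r'=1-r,3-r,\ldots,r-1$ and $r''=1-r,2-r,\ldots,r$, and similarly for $s',s''$. Match each $(r',s')$ with the four points $(r',s')+\{0,1\}^2$. The corresponding quotient is $1+O((1+|r'|+|s'|)^{-1})$. Hence $|c_{r,s}|\leq e^{C\sqrt{rs}}$, locally uniformly in $m\in\C^4$.

Consider Zamolodchikov's equation
\begin{equation}\label{rec}
R(\la)=1+\sum_{r,s\geq1}\frac{2\la_{r,s}\,c_{r,s}\,q^{rs}}{\la^2-\la_{r,s}^2}\,R(\la_{r,-s}).
\end{equation}
For the vector $(R(\la_{r,-s}))\in\ell^\infty$ this is a linear equation with an operator of the form $1-{\cal A}(q,m)$. Here ${\cal A}$ is compact, holomorphic for $|q|<1$, $m\in\C^4$, and zero at $q=0$. So there is a unique solution $R_m(\la,\tau)$ meromorphic in $(\tau,m)$. It tends to $1$ when $\la\to\infty$ with $|\la|\,{\rm dist}(\la,\Lambda)$ bounded below. Set
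$$
F_m(\tau)=n_m(\la)R_m(\la,\tau)\,e^{-\pi i\tau\la^2}.
$$
For generic $m$ it lies in ${\cal S}_m$. Let $m^-=(-m_1,m_2,m_3,m_4)$. Passing to $m^-$ multiplies $c_{r,s}$ by $(-1)^{rs}$, so
\begin{equation}\label{T}
R_m(\la,\tau+1)=R_{m^-}(\la,\tau).
\end{equation}

\begin{theorem}\label{mod}
For every real $m$ the function $F_m(\tau)\in L^2(\R_+,\nu)$ is holomorphic in the upper half-plane. Its values span a dense subspace, and
\begin{equation}\label{S}
U_mF_m(\tau)=\zeta\,\tau^{-k}F_{m'}(-1/\tau)
\end{equation}
for a constant $\zeta$ of modulus one.
\end{theorem}

{\bf Proof}. {\it Step 1. Powers of $L$}. Let $m$ be generic, $f=F_m(\tau)$, and $\tilde f=\sigma_mf$. Expand $L^Nf$ as a sum over walks of $N$ steps $b,0,-b$. Take a walk ending at $\pm(N-d)b$. Its coefficient is $\sigma_m(\pm\la+(N-d)b)/\sigma_m(\pm\la)$ times at most $d$ further factors. Each of them is a translate of $B_{-m}$ or of $A_m(\la)A_m(b-\la)$. There are at most $(CN)^d$ such walks.

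The terms have poles on the imaginary axis only at points of $\Lambda$ of modulus $O(N)$. Remove discs of radius $\delta/N$ around these points. On the rest of the axis, and on the boundaries of the discs,
\begin{equation}\label{LN}
\sigma_mL^Nf(\la)=\tilde f(\la+Nb)+\frac{\sigma_m(\la)}{\sigma_m(-\la)}\tilde f(-\la+Nb)
+O\Bigl(\sum_{d=1}^N(2N)^{Cd}\sum_\pm|\tilde f(\pm\la+(N-d)b)|\Bigr).
\end{equation}
The left side is holomorphic in the discs, so the maximum principle bounds it there.

Put $t=\Im\tau$, $t'=\Im(-1/\tau)$ and $Y=N\cos\theta$. On the line $\Re\la=Y$ the function $|e^{-\pi i\tau\la^2}|$ is a Gaussian of height $e^{\pi Y^2/t'}$, centered at a point of modulus $Y|\tau|/t$. Since $N^2-(N-d)^2\geq Nd$, the last term of (\ref{LN}) is negligible in $L^2$. So are the discs. If $\arg\tau$ is close to $\pi/2$, the first two terms are concentrated on opposite halves of the axis. For such $\tau$, (\ref{jost}) and Lemma \ref{diff}b) give
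\begin{equation}\label{norm}
\|(2\cos2\pi b\la')^NU_mf\|^2=\|L^Nf\|^2\sim|C_0|^2\,(Y|\tau|/t)^{2k-1}(2t)^{-1/2}e^{2\pi Y^2/t'},\qquad N\to\infty .
\end{equation}

{\it Step 2. Growth of the transform}. Let $\tau=it$, and write $U_mf=n_{m'}R'\,e^{\pi\la'^2/t}$. By (\ref{LN}), for $P\geq0$,
$$
|\sigma_mL^Nf(iP)|\leq(2+N+P)^C\sum_{d=0}^N(2+N)^{Cd}\exp\Bigl(\pi t(N-d)^2\cos^2\theta-\pi t\bigl(P-(N-d)\sin\theta\bigr)^2\Bigr).
$$
Let $\la'=y+ix$ be as in Lemma \ref{bound}, with $x\geq0$. Integrating against the estimate of that lemma, we get
$$
|2\cos2\pi b\la'|^N\,|\sigma_{m'}U_mf(\la')|\leq(2+N+|\la'|)^C\exp\bigl(\pi tN^2\cos^2\theta+2\pi yN\sin\theta+\pi y^2/t\bigr).
$$
Let $N$ be the integer part of $x/(t\cos\theta)$. Then $|2\cos2\pi b\la'|^N\geq C^{-1}e^{2\pi N(x\cos\theta+y\sin\theta)}$, and therefore
$$
|\sigma_{m'}U_mf(\la')|\leq(2+|\la'|)^Ce^{\pi(y^2-x^2)/t}.
$$
The same argument with $1/b$ in place of $b$ covers $x\leq0$.

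By (\ref{jost}), evenness and the maximum principle, $R'$ has polynomial growth away from its poles $\pm\la_{r,s}$. Its residues satisfy (\ref{ZR}) for $m'$ and $-1/\tau$. By Liouville's theorem $R'$ satisfies (\ref{rec}) with $1$ replaced by a polynomial.

{\it Step 3. The weight}. Suppose that for some $\tau$ we have $U_mf=n_{m'}R'e^{\pi i\la'^2/\tau}$, with $R'=(j+o(1))\la'^D$ on the imaginary axis. By Laplace's method the left side of (\ref{norm}) is
\begin{equation}\label{norm2}
(|j|^2+o(1))\,|C_0|^2\,(Y/t')^{2k-1+2D}(2t')^{-1/2}e^{2\pi Y^2/t'}.
\end{equation}
Comparing with (\ref{norm}), we see that the polynomial in Step 2 is a non-zero constant. So $U_mF_m(\tau)=j(\tau)F_{m'}(-1/\tau)$ for imaginary $\tau$ outside a discrete set. By analytic continuation this holds for all $\tau$, with $j$ meromorphic. Now (\ref{norm}) and (\ref{norm2}) give $|j(\tau)|=|\tau|^{-k}$ on an open set. This proves (\ref{S}) for generic $m$, as an identity of meromorphic functions.

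{\it Step 4. There are no poles}. Let ${\cal P}$ be the polar divisor of the solution of (\ref{rec}) in the variables $(\tau,m)$, $m\in\C^4$. Over a bounded set of $m$, the function $\Im\tau$ is bounded on ${\cal P}$. So the projection of ${\cal P}$ to $\C^4$ has discrete fibers, and is open on each component. Let $G$ be the group generated by $(\tau,m)\mapsto(-1/\tau,m')$ and $(\tau,m)\mapsto(\tau+1,m^-)$. It acts on $m$ through a finite group, since it acts by isometries of the lattice $D_4$.

Suppose that a component ${\cal P}_0$ has a point with real $m$. Then it contains the graph of a holomorphic function $\tau(m)$ over a ball with real center. For almost all real $m$ the point $\tau(m)$ is a pole of $F_m$. By (\ref{T}) and (\ref{S}) its $G$-translates lie in ${\cal P}$. Real points are a set of uniqueness, so $G{\cal P}_0$ is a union of components of ${\cal P}$.

The projection of $G{\cal P}_0$ to $\C^4$ is open. It is also closed: we can move $\tau$ to the standard fundamental domain, where it stays in a compact set. So it is all of $\C^4$. But for $im=(0,\,b/2,\,1/(2b),\,Q/2)$ all $c_{r,s}$ vanish, and there are no poles. This contradiction shows that $F_m$ is holomorphic for all real $m$. Formula (\ref{S}) extends to them by continuity.

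{\it Step 5. Density}. Write $R_m=\sum_{j\geq0}q^jR_j$, where $R_0=1$ and $|R_j|\leq C^j$ on the imaginary axis. Let $\psi$ be orthogonal to all $F_m(\tau)$, and let $\omega$ be the image of the measure $\overline\psi\,n_m\nu\,dP$ under $P\mapsto P^2$. The sum over $j$ of the measures $R_j\omega$ translated by $j$ has zero Laplace transform. By induction $\omega$ vanishes on each $[j,j+1)$. So $\psi=0$. The theorem is proved.

\subsection{Tempered subrepresentations}

We say that $\bP^2\geq h$ on a subspace $V$ if the spectral measures for $\bP^2$ of all vectors of $V$ are supported in $[h,\infty)$.

\begin{proposition}\label{ineq}
There is a curve $\alpha_3$, such that $\alpha_1,\alpha_2,\alpha_3$ realize the three splittings of the punctures into pairs, with the following property. Let $V\subset\cH(Z)$ be a non-zero tempered subrepresentation on which $\bP_{\alpha_i}^2\geq h_i$ for $i=1,2,3$. Then
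$$
h_1+h_2+h_3\leq P_1^2+P_2^2+P_3^2+P_4^2-\eta .
$$
\end{proposition}

{\bf Proof}. The group $\Gamma(2)/\pm1$ is freely generated by its parabolic generators at the cusps $\infty$ and $0$. By (\ref{S}), $F=F_m$ is a modular form of weight $k$ for it. Up to scalars of modulus one, the two generators act by $e^{2\pi i\bP^2_{\alpha_1}}$ and $e^{2\pi i\bP^2_{\alpha_2}}$.

By (\ref{T}), $F_m(\tau+1)=\omega F_{m^-}(\tau)$, where $\omega$ is multiplication by the unimodular function $e^{\pi iP^2}n_m/n_{m^-}$. So the expansion of $F$ at the cusp $1$ is governed by the operator $\bP$ which $U_{m^-}\omega^{-1}$ transforms into multiplication by $P$. The parabolic generators at the three cusps have product one, and the values of $F$ span a dense subspace. By the lantern relation $e^{2\pi i\bP^2}$ is therefore proportional to the Dehn twist along a curve $\alpha_3$ of the third kind.

Vectors band-limited for $\bP_{\alpha_1}$ are regular for $\bP_{\alpha_3}$ by Lemma \ref{band}. They are regular for $\bP$ by the same lemma, applied to the sphere with $P_1$ and $P_2$ exchanged. They are dense, so $\bP=\bP_{\alpha_3}$ by Lemma \ref{thr}.

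Let $F_V\neq0$ be the projection of $F$ to $V$. In the local parameter $q$ at the $i$-th cusp it is $O(|q|^{h_i})$. The Jacobi forms $\vartheta_2^4,\vartheta_4^4,\vartheta_3^4$ have weight $2$, and each has a single simple zero, at $\infty,0,1$ respectively. Suppose that the inequality fails, that is, $k-2\sum h_i<1$. Then for a suitable $\delta>0$ the function
$$
G=F_V\;\vartheta_2^{\delta-4h_1}\,\vartheta_4^{\delta-4h_2}\,\vartheta_3^{\delta-4h_3}
$$
is a holomorphic $V$-valued form of weight $\kappa\in(0,1)$ which decays exponentially at all cusps.

Write $\tau=x+iy$. For compactly supported functions on the half-plane
\begin{equation}\label{hardy}
\int|2\overline\partial G|^2y^\kappa\,dx\,dy\geq\frac{(1-\kappa)^2}4\int|G|^2y^{\kappa-2}\,dx\,dy .
\end{equation}
Indeed, for a Fourier mode $G=e^{i\xi x}y^{-\kappa/2}g(y)$ integration by parts gives
$$
\int\Bigl|g'+\Bigl(\xi-\frac\kappa{2y}\Bigr)g\Bigr|^2dy=\int\Bigl|g'+\Bigl(\kappa\xi-\frac1{2y}\Bigr)g\Bigr|^2dy+\int\Bigl((1-\kappa^2)\xi^2+\frac{(1-\kappa)^2}{4y^2}\Bigr)|g|^2dy .
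$$
Thus (\ref{hardy}), with integrals over the modular curve, holds for smooth compactly supported forms of weight $\kappa$ with values in a multiple of the regular representation.

It then holds for every tempered representation. For it suffices to check it on finite sums of Poincar\'e series of functions $\chi_i(\tau)v_i$, with $\chi_i$ of compact support. For these both sides are fixed finite linear combinations of the matrix coefficients $\langle gv_i,v_j\rangle$. Applying (\ref{hardy}) to cutoffs of our holomorphic form, we get $G=0$, a contradiction. The proposition is proved.

\vskip 3mm
The next proof quantizes a flow on the Farey tree of the kind used by Bowditch \cite{B} for McShane's identity.

\begin{proposition}\label{large}
Let $a\in{\cal J}(\Gamma_Z)$. The norm of $a$ in $\cH(Z)$ tends to zero as $\max_j|P_j|\to\infty$.
\end{proposition}

{\bf Proof}. Fix a puncture of momentum $P$. The group $\Gamma_Z$ acts freely and cocompactly on the trivalent Farey tree. Its vertices are the tetrahedral triangulations. Its edges are the triangulations obtained from them by flipping one of the three arcs at our puncture. At an edge two arcs remain at the puncture, with variables $x',x''$ satisfying $x'+x''=2P$. An orientation of the edge orders these two arcs. Attach to the oriented edge the operator
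$$
\Theta=\phi(x')-\phi(-x'')=\phi(x')-\phi(x'-2P).
$$
By {\bf B3} it is bounded, $\Theta/2P\geq-C/|P|$, and the operators of the two orientations add up to $2P$.

At a vertex let $x_i$, $i\in\Z/3$, be the three variables, with $\eps_{i+1,i}=1$. The outgoing edges carry
$$
\Theta_i=\phi\bigl(x_{i+1}-\phi(-x_i)\bigr)-\phi\bigl(-x_{i-1}-\phi(x_i)\bigr).
$$
Replace $x$ by $x+s$ in {\bf B4} and differentiate at $s=0$. On Schwartz vectors this gives $\phi(x+\phi(y))=\phi(x)+\phi(y-\phi(-x))$. Hence
$$
\phi\bigl(y-\phi(-x)\bigr)-\phi\bigl(-x-\phi(y)\bigr)=x+\phi(y)-\phi(x).
$$
Summing over $(x,y)=(x_i,x_{i+1})$ we get $\Theta_1+\Theta_2+\Theta_3=2P$.

Take a sequence of spaces $\cH_n=\cH(Z)$ with $|P|\to\infty$. In the algebra $\prod B(\cH_n)/\bigoplus B(\cH_n)$ the elements $\Theta/2P$ are positive. They form an equivariant finitely additive probability measure on the cylinder sets of the boundary of the tree. By Stinespring's theorem the limit representation of $\Gamma_Z$ is contained in a covariant representation of the algebra of continuous functions on the boundary. The action on the boundary is amenable, so this representation is tempered \cite[Chapters 4, 5]{BO}. Thus it kills $a$. The proposition is proved.

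\section{Irreducibility}

\begin{theorem}\label{main}
Let $|b|=1$ and $1<c<13$. Let $\Sigma$ be a connected surface of genus $g$ with $n\geq1$ punctures and $3g-3+n\geq2$. Suppose that
$$
\sum_{p\in J}P_p^2<\frac{13-c}{24}
$$
for every set $J$ of at most three punctures. Then the projective representation of $\Gamma_\Sigma$ in $\cH(\Sigma)$ is irreducible, and so is its restriction to any subgroup of finite index.
\end{theorem}

{\it Moving a puncture}. Fix a puncture $p$, and let $\overline\Sigma$ be the surface with $p$ filled in. Choose a pants decomposition $\overline\mu$ of $\overline\Sigma$ of the following type. For $g=0$ it is arbitrary. For $g=1$ it consists of parallel non-separating curves. For $g\geq2$ start from a decomposition of the closed surface whose dual graph is $3$-edge-connected: the theta graph, the tetrahedron or a prism. Replace one of its curves by parallel copies, with one puncture between any two consecutive copies.

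Let ${\cal M}$ be the set of multicurves $\mu\subset\Sigma$ which map bijectively onto $\overline\mu$. The complement of $\mu$ consists of pairs of pants and one sphere with four holes $Z_\mu$, which contains $p$. A curve in $Z_\mu$ is {\it allowed} if $g=0$, or if it encloses $p$ together with a hole coming from a curve $\beta\in\mu$. In the latter case we denote it by $\beta'$. Replacing $\beta$ by $\beta'$ gives another element of ${\cal M}$: the puncture has moved across $\beta$.

\begin{lemma}\label{fib}
There is a decomposition $\cH(\Sigma)=\int_{\R_+^\mu}\cH(Z_\mu)\,dP$ which diagonalizes the operators $\bP_\beta$, $\beta\in\mu$. The length operator of any allowed curve acts in the fibers as its length operator in $Z_\mu$.
\end{lemma}

{\bf Proof}. Cut along the curves of $\mu$ one at a time. The space of a pair of pants is one-dimensional. Let $\gamma$ be allowed, or a curve of $\mu$. By Proposition \ref{cut}c) it suffices that, until $\gamma$ is cut, it forms an admissible pair with each curve being cut, in the surface obtained so far.

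For $g\leq1$ this is automatic. For $g\geq2$ each of our curves corresponds to an edge of the dual graph. Curves from different edges do not separate $\Sigma$, and form an admissible pair. Two curves from the same edge bound an annulus with punctures. The rest of the surface contains a puncture as soon as a curve from another edge has been cut. So begin with two curves from different edges. These two cuts commute, so for a given $\gamma$ we may assume that the first is from an edge other than that of $\gamma$. The lemma is proved.

\vskip 3mm
Let $\Gamma'\subset\Gamma_\Sigma$ be a normal subgroup of finite index. A {\it frame} is an element $\mu\in{\cal M}$ with two allowed curves in $Z_\mu$ meeting twice. Every $\mu$ belongs to a frame. The two twists generate a free group $F\cong\Gamma_{Z_\mu}$. It acts on $\cH(\Sigma)$ by the operators $e^{2\pi i\bP^2}$, and in the fibers this is the action of Section 4.

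\begin{proposition}\label{desc}
Under the assumptions of Theorem \ref{main}, a vector killed by ${\cal J}(F\cap\Gamma')$ for all frames is zero.
\end{proposition}

{\bf Proof}. Let $\cH_1$ be the space of such vectors. Each $F$ permutes the frames. So it preserves $\cH_1$, and its representation there is tempered. Suppose that $\cH_1\neq0$. Put $H_\mu=\sum_{\beta\in\mu}\bP_\beta^2$. Let $h\geq0$ be the largest number such that $H_\mu\geq h$ on $\cH_1$ for all $\mu\in{\cal M}$. Given $\delta>0$, choose a frame for which the inequality $H_\mu\geq h+\delta$ fails on $\cH_1$.

Use the decomposition of Lemma \ref{fib}. Let $V(P)\subset\cH(Z_\mu)$ be the closed span of the values at $P$ of a countable dense $F$-invariant subset of $\cH_1$. For almost all $P$ it is a tempered subrepresentation. On a set of positive measure $V(P)\neq0$ and $H_\mu(P)<h+\delta$.

Let $\beta\in\mu$ give a hole of $Z_\mu$, and let $\beta'$ be the corresponding one of the curves $\alpha_1,\alpha_2,\alpha_3$ of Proposition \ref{ineq}. By the definition of $h$ we have $H_\mu-\bP^2_\beta+\bP^2_{\beta'}\geq h$ on $\cH_1$. So for almost all $P$ in our set
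$$
\bP_{\beta'}^2\geq P_\beta^2-\delta\quad\mbox{on }V(P).
$$
For a hole which is a puncture of $\Sigma$ use the bound $0$. In the inequality of Proposition \ref{ineq} the terms $P_\beta^2$ now cancel. What remains is
$$
\eta\leq3\delta+\sum_{p'\in J}P_{p'}^2,
$$
where $J$ is the set of punctures of $\Sigma$ in $Z_\mu$. It has at most three elements. For small $\delta$ this contradicts the assumption. The proposition is proved.

\vskip 3mm
{\bf Proof of Theorem \ref{main}}. It suffices to treat a normal subgroup $\Gamma'$ of finite index. Let $E$ be a unitary operator commuting with $\pi(\Gamma')$. We show that it is a scalar.

Let $\alpha$ be an admissible curve which stays essential in $\overline\Sigma$. After applying to $\overline\mu$ a high power of a pseudo-Anosov class, we may assume that all its curves intersect $\alpha$. Take a frame, an element $a\in{\cal J}(F\cap\Gamma')\subset{\cal J}(F)$, and a continuous function $\chi$ vanishing near $0$. The operator $X=\chi(a^*a)$ commutes with $E$. By Proposition \ref{large} it vanishes in all fibers in which some hole of $Z_\mu$ has large momentum. So its range is band-limited for a curve intersecting $\alpha$. By Lemma \ref{band} it consists of vectors regular for $\bP_\alpha$.

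By Proposition \ref{desc} the ranges of all these $X$ span a dense subspace. It is preserved by $E$. So its vectors are regular for both $\bP_\alpha$ and $E^{-1}\bP_\alpha E$. Since $E$ commutes with a power of the Dehn twist along $\alpha$, Lemma \ref{thr} shows that $E$ commutes with $\bP_\alpha$.

Any admissible curve $\alpha$ intersects a curve $\gamma$ of the kind just treated. The vectors band-limited for $\bP_\gamma$ are dense, preserved by $E$, and regular for $\bP_\alpha$. So $E$ commutes with the length operators of all admissible curves.

In particular $E$ acts fiberwise in Lemma \ref{fib}. In almost every fiber it commutes with the length operators of the two curves of a frame. Each of them has simple spectrum, so $E$ is a function of either. The kernel (\ref{ker}) is analytic, hence non-zero almost everywhere, so these functions are constant. Thus $E=e_\mu\bigl((\bP_\beta)_{\beta\in\mu}\bigr)$ for a function $e_\mu$ on $\R_+^{\overline\mu}$.

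Let $\mu'$ be obtained by replacing $\beta$ with $\beta'$. The joint spectral measure of the length operators of $\mu\cup\{\beta'\}$ is equivalent to Lebesgue measure. So $e_\mu=e_{\mu'}$, and this function does not depend on the variable of $\beta$. The puncture can be moved successively across every curve of $\overline\mu$. Hence $e_\mu$ is constant. The theorem is proved.

\vskip 3mm
{\bf Remark}. Proposition \ref{desc} also shows that the representation is not tempered, already on a free subgroup generated by two Dehn twists. The assumption $c<13$ is used only in the last line of its proof.

\section{The double gamma function and the quantum dilogarithm}

The following properties are standard; see \cite{FKV}, \cite[Section 2]{K2} and the appendices of \cite{E}. All four functions are invariant under $b\to1/b$.

\vskip 3mm
{\bf The double gamma function.}

\noindent{\bf (A1)} The Barnes function $\Gamma_b(z)$ is meromorphic and has no zeros. Its poles are simple and lie at $-jb-l/b$, $j,l\geq0$. One has $\overline{\Gamma_b(z)}=\Gamma_b(\overline z)$.
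$$
z\,\Gamma_b(z)\Gamma_b(z+Q)=\Gamma_b(z+b)\Gamma_b(z+1/b).\leqno{\bf (A2)}
$$
$$
\log\Gamma_b\Bigl(\frac Q2+z\Bigr)=\Bigl(\frac{Q^2-2}{24}-\frac{z^2}2\Bigr)\log z+\frac34z^2+{\rm const}+o(1).\leqno{\bf (A3)}
$$
Here $z\to\infty$ with $\Re z$ bounded below.

\vskip 3mm
{\bf The double sine function and the quantum dilogarithm.} Put $S_b(z)=\Gamma_b(z)/\Gamma_b(Q-z)$. Then
$$
S_b(z+b)=2\sin(\pi bz)S_b(z),\qquad S_b(z)S_b(z+rb+s/b)=(-1)^{rs}S_b(z+rb)S_b(z+s/b).\leqno{\bf (B1)}
$$
{\bf (B2)} In a vertical strip $S_b(z)\sim C_\pm e^{\mp\pi iz(z-Q)/2}$ as $\Im z\to\pm\infty$, with exponentially small relative error. In particular $|S_b(y+ix)|\asymp e^{\pi(y-Q/2)|x|}$ for large $|x|$.

\vskip 2mm
\noindent{\bf (B3)} Put
$$
\Phi(x)=e^{\pi i(Q^2-2)/24}\,e^{\pi ix^2/2}\,S_b\Bigl(\frac Q2+ix\Bigr),\qquad \phi(x)=\frac{\Phi'(x)}{2\pi i\,\Phi(x)} .
$$
For real $x$ one has $|\Phi(x)|=1$, and $\Phi(x)\to1$ as $x\to-\infty$. Further, $\phi(x)-\phi(-x)=x$, and $\phi(x)-\max(x,0)$ is real and bounded. In the notation of \cite{FG1}, $\Phi(x)=\Phi^\hbar(2\pi bx)^{-1}$ and $2\pi b\,\phi(x)=\phi^\hbar(2\pi bx)$.

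\vskip 2mm
\noindent{\bf (B4)} If $[y,x]=1/2\pi i$, then $\Phi(y)\Phi(x)=\Phi(x)\Phi(x+y)\Phi(y)$.

\end{document}
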